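\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\def\<{\langle}\def\>{\rangle}\def\sT{{\sf T}}\def\eps{\varepsilon}
\def\E{{\mathbb E}}\def\P{{\mathbb P}}\def\Q{{\mathbb Q}}\def\reals{{\mathbb R}}
\def\Tr{{\rm Tr}}\def\Var{{\sf Var}}\def\op{{\rm op}}\def\dist{{\rm dist}}
\def\GOE{{\sf GOE}}\def\normal{{\sf N}}\def\Adv{{\sf Adv}}\def\sdp{{\sf sdp}}\def\ALG{{\rm ALG}}
\def\bA{{\boldsymbol A}}\def\bB{{\boldsymbol B}}\def\bG{{\boldsymbol G}}\def\bI{{\boldsymbol I}}
\def\bM{{\boldsymbol M}}\def\bQ{{\boldsymbol Q}}\def\bR{{\boldsymbol R}}\def\bU{{\boldsymbol U}}
\def\bV{{\boldsymbol V}}\def\bW{{\boldsymbol W}}\def\bX{{\boldsymbol X}}\def\bY{{\boldsymbol Y}}
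\def\bZ{{\boldsymbol Z}}\def\bPi{{\boldsymbol\Pi}}\def\bSigma{{\boldsymbol\Sigma}}
\def\bLambda{{\boldsymbol\Lambda}}\def\hbX{\widehat{\boldsymbol X}}\def\tbW{\tilde{\boldsymbol W}}
\def\ba{{\boldsymbol a}}\def\bb{{\boldsymbol b}}\def\be{{\boldsymbol e}}\def\bff{{\boldsymbol f}}
\def\bg{{\boldsymbol g}}\def\bm{{\boldsymbol m}}\def\bu{{\boldsymbol u}}\def\bv{{\boldsymbol v}}
\def\bw{{\boldsymbol w}}\def\bx{{\boldsymbol x}}\def\by{{\boldsymbol y}}\def\bz{{\boldsymbol z}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}\def\cK{{\mathcal K}}

\title{From Low-Degree Polynomials to Semidefinite Programs:\\
Optimality of Approximate Message Passing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A rank-one $n\times n$ matrix, whose factor has i.i.d.\ entries, is observed in Gaussian noise.
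Bayes approximate message passing (AMP) is conjectured to be the most accurate polynomial-time
estimator. We prove this conjecture for convex relaxations. For every bounded prior, and every
signal-to-noise ratio outside a countable set, no penalized estimator represented by a
semidefinite program of size $\exp(o(n^{1/6}))$ is more accurate than Bayes AMP. This class includes
the sum-of-squares relaxations of maximum likelihood of degree $o(n^{1/6}/\log n)$.

The proof rests on a general theorem that converts low-degree lower bounds into lower bounds
against all semidefinite programs. If polynomials of degree $D$ cannot distinguish a planted
distribution from a Gaussian or product null, then no convex set of semidefinite complexity
$\exp(cD^{1/6})$ separates the two in a way that tolerates a little noise. In particular,
pseudo-calibrated moment matrices are positive semidefinite up to an exponentially small error.
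This establishes a form of the pseudo-calibration conjecture.

As further applications, semidefinite programs of size $\exp(n^{1/6}/\log n)$ cannot improve the
spectral bound on the Sherrington--Kirkpatrick ground state, and improving on a random assignment
for Max-3XOR requires size $\exp(\Omega(n^{1/6}))$.
\end{abstract}

\section{Introduction}

In the rank-one spiked model we observe the symmetric matrix
\begin{align}
\bA=\frac{\lambda}{n}\,\bx_0\bx_0^{\sT}+\bW\,,\label{eq:model}
\end{align}
and want to estimate $\bx_0\in\reals^n$, whose entries are drawn independently from a known
distribution. Here $\bW\sim\GOE(n)$: the entries $(W_{ij})_{i\le j}$ are independent centered Gaussians,
of variance $1/n$ off the diagonal and $2/n$ on it.

Montanari and Venkataramanan \cite{MV21} determined the accuracy of approximate message passing
(AMP) started from the top eigenvector of $\bA$. With the best choice of nonlinearities, called
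Bayes AMP, it is given by the smallest positive fixed point of a scalar recursion. The Bayes-optimal
accuracy is given by a fixed point of the same recursion \cite{LM19}, which can be strictly larger.
The main question left open in \cite{MV21} is the conjecture, which comes from statistical physics,
that no efficient algorithm closes this gap.

An unconditional proof is out of reach, so the conjecture is studied one class of algorithms at a
time. Bayes AMP is optimal among first-order methods \cite{CMW20,MWu24} and among polynomials of
constant degree \cite{MWe25}. For polynomials of growing degree, the threshold was located in
\cite{SW25}, and the exact error was recently obtained up to degree $o(n^{1/60})$ in \cite{Li26}
and up to degree $o(n)$ in \cite{FJSW26}.

These results leave out semidefinite programming (SDP), the other main source of efficient
estimators. The basic relaxation for binary signals was studied in \cite{MS16,JMR16}. However, a
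relaxation can be tailored to the prior, and can be strengthened through the sum-of-squares (SoS)
hierarchy. Lower bounds for this hierarchy are proved by \emph{pseudo-calibration} \cite{BHK19},
which produces a candidate solution from a planted distribution. The difficulty is to show that the
candidate is positive semidefinite. This has required a long combinatorial analysis for each
problem, see for instance \cite{BHK19,GJJ20}, and the resulting bounds concern certification rather
than estimation error.

The pseudo-calibration conjecture \cite{HKP17,Hop18,RSS18} predicts that such an analysis is
unnecessary: for problems that are robust to noise, the failure of low-degree polynomials should
imply the failure of SoS. Hopkins et al.\ \cite{HKP17} reduced SoS to spectral methods on
matrix-valued polynomials, and left open the passage to scalar ones. The low-degree heuristic is
now known to fail for general algorithms \cite{BHJK25}, and its rigorous consequences have begun to
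be investigated \cite{HKK26}.

Still less is known about SDPs outside the hierarchy. Lee, Raghavendra and Steurer \cite{LRS15}
proved lower bounds of the form $\exp(n^{c})$ for exact formulations, but only
$n^{\Omega(\log n/\log\log n)}$ for approximation within a constant factor. To our knowledge, bounds
of the form $\exp(n^c)$ for the latter task were available only for linear programs \cite{KMR17}.

In this paper we prove that a low-degree lower bound at degree $D$ implies a lower bound against
\emph{every} semidefinite relaxation of size $\exp(cD^{1/6})$ (Theorem \ref{thm:main}). The theorem
requires no symmetry and no structure of the planted distribution. Combined with a conditioning
argument, it shows that semidefinite estimators cannot improve on Bayes AMP (Theorem \ref{thm:amp}).

The paper is organized as follows.
\begin{description}
\item[Section \ref{sec:est}] defines semidefinite estimators and compares them with Bayes AMP.
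\item[Section \ref{sec:cert}] gives two applications to certification and approximation.
\item[Section \ref{sec:main}] states the general results, including positivity of pseudo-calibration.
\item[Section \ref{sec:outline}] outlines the proofs and indicates the origin of the tools used.
\end{description}
Complete proofs are in Appendices \ref{app:sos} to \ref{app:cert}.

\section{Estimation of symmetric rank-one matrices}\label{sec:est}

Fix $\lambda>0$. The entries of $\bx_0$ are i.i.d.\ copies of a bounded, non-constant random
variable $X_0$ with $\E X_0^2=1$, independent of $\bW$. We write $o_P(1)$ for a term that vanishes
in probability as $n\to\infty$.

\subsection{Semidefinite estimators}

The \emph{semidefinite complexity} $\sdp(\cK)$ of a convex set $\cK\subseteq\reals^m$ is the smallest
$r$ for which there is an affine space $\cA$ with
\begin{align}
\cK=\big\{\bz:\ (\bz,\bQ)\in\cA\ \mbox{ for some $r\times r$ matrix }\bQ\succeq 0\big\}\,.\label{eq:lift}
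\end{align}
There is no restriction on the coefficients that define $\cA$, nor on the time needed to find them.

We consider programs of the form
\begin{align}
\mbox{maximize }\ \<\bA,\bX\>-u\qquad\mbox{subject to }\ (\bX,u)\in\cK_n\,,\label{eq:program}
\end{align}
where $\cK_n$ is a nonempty convex subset of $\{(\bX,u):\bX\succeq0,\ \Tr\,\bX\le1,\ u\ge0\}$. It may
depend arbitrarily on $n$, $\lambda$ and the prior. The solution $\hbX$ is an estimate of
$\bx_0\bx_0^{\sT}/n$. Taking $\cK_n$ to be an epigraph gives the maximization of $\<\bA,\bX\>-R(\bX)$
for a convex penalty $R$.

This class contains principal component analysis, the relaxation with constant diagonal of
\cite{MS16,JMR16}, the $\ell_1$-penalized relaxations for sparse spikes, and least squares over any of
their feasible sets. All of these have polynomial size. It also contains the degree-$d$ SoS
relaxations of maximum likelihood, which have size $n^{O(d)}$.

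\subsection{Comparison with Bayes AMP}

For $G\sim\normal(0,1)$ independent of $X_0$, define
\begin{align}
q(\gamma)=\E\big\{\E(X_0\,|\,\sqrt\gamma X_0+G)^2\big\}\,,\qquad
\gamma_*=\inf\big\{\gamma>0:\ \lambda^2q(\gamma)<\gamma\big\}\,.
\end{align}
State evolution for Bayes AMP is the recursion $\gamma\mapsto\lambda^2q(\gamma)$. If $\lambda>1$ or
$\E X_0\ne0$, let $\gamma_{\ALG}$ be its smallest positive fixed point. Otherwise let
$\gamma_{\ALG}=0$. Bayes AMP achieves normalized correlation $\sqrt{\gamma_{\ALG}}/\lambda$ with
$\bx_0$, and hence squared error $1-\gamma_{\ALG}^2/\lambda^4$ for the matrix
$\bx_0\bx_0^{\sT}/n$ \cite{MV21}.

The definitions give $\gamma_{\ALG}(\lambda)\le\gamma_*(\lambda)\le\gamma_{\ALG}(\lambda')$ for all
$\lambda'>\lambda$. Therefore $\gamma_*=\gamma_{\ALG}$ except at the countably many jumps of the
monotone function $\gamma_{\ALG}$.

\begin{theorem}\label{thm:amp}
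Assume $\sdp(\cK_n)\le\exp(o(n^{1/6}))$. Let $(\hbX,\hat u)\in\cK_n$ be any solution of
\eqref{eq:program} whose value is within $o(1)$ of the optimum. Then
\begin{align}
\frac1n\<\bx_0,\hbX\bx_0\>&\le\frac{\gamma_*}{\lambda^2}\,\|\hbX\|_{\op}+o_P(1)\,,\label{eq:overlap}\\
\Big\|\hbX-\frac1n\bx_0\bx_0^{\sT}\Big\|_F^2&\ge1-\frac{\gamma_*^2}{\lambda^4}-o_P(1)\,.\label{eq:mse}
\end{align}
Further, for fixed $\delta>0$, every unit eigenvector $\bv$ of $\hbX$ with eigenvalue at least $\delta$
satisfies
\begin{align}
\frac{|\<\bv,\bx_0\>|}{\|\bx_0\|_2}\le\frac{\sqrt{\gamma_*}}{\lambda}+o_P(1)\,.\label{eq:evec}
\end{align}
\end{theorem}

\begin{remark}
The theorem does not cover all polynomial-time algorithms. The data enter \eqref{eq:program} only
through the objective, and we do not allow arbitrary post-processing of $\hbX$. Tuning is allowed:
the proof applies unchanged if $\cK_n$ is selected, after seeing $\bA$, from a fixed list of
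$\exp(o(n^{1/6}))$ programs.
\end{remark}

\subsection{Two examples}

\noindent{\bf Sparse spike.} Let $X_0=\pm\rho^{-1/2}$ with probability $\rho/2$ each, and $X_0=0$
otherwise. For $\lambda<1$ we have $\gamma_*=0$, so every estimator covered by Theorem
\ref{thm:amp} has vanishing overlap with the spike.

The bound on the size is essential here. Consider the unit vectors $\bv$ with at most $2\rho n$
nonzero entries, all of equal magnitude. A union bound gives
$|\<\bv,\bW\bv\>|\le C\sqrt{\rho\log(e/\rho)}$ for all of them, with high probability. Maximizing
$\<\bA,\bX\>$ over the convex hull of the matrices $\bv\bv^{\sT}$ therefore gives overlap at least
$1-C'\lambda^{-1}\sqrt{\rho\log(e/\rho)}$, which is close to $1$ for small $\rho$.

\medskip
\noindent{\bf Block model.} Below the spectral threshold the argument applies to any fixed rank.

\begin{proposition}\label{prop:rank}
Fix $k$ and $\lambda\in(0,1)$. Let $\bA=(\lambda/n)\bV\bV^{\sT}+\bW$, where the rows of
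$\bV\in\reals^{n\times k}$ are i.i.d.\ from a fixed bounded distribution with mean zero and identity
covariance. Then $\<\hbX,\bV\bV^{\sT}\>/n=o_P(1)$ for $\hbX$ as in Theorem \ref{thm:amp}.
\end{proposition}

This covers the Gaussian block model of \cite{MV21} with i.i.d.\ labels and any number of blocks.

\section{Certification and approximation}\label{sec:cert}

The maximum of $\<\bx,\bW\bx\>/n$ over $\bx\in\{\pm1\}^n$ converges to the Parisi value, about
$1.526$. The top eigenvalue certifies the upper bound $2$. Ghosh et al.\ \cite{GJJ20} proved that SoS
of degree $n^{c}$ does no better, for a small $c>0$. The same holds for every semidefinite relaxation.

\begin{corollary}\label{cor:sk}
Let $\cK_n$ contain $\bx\bx^{\sT}/n$ for all $\bx\in\{\pm1\}^n$, and assume
$\sdp(\cK_n)\le\exp(n^{1/6}/\log n)$. Then $\sup_{\bX\in\cK_n}\<\bW,\bX\>\ge2-o_P(1)$.
\end{corollary}

The method is not tied to Gaussian noise. Index by $e=(T,b)$ the $N=2\binom n3$ equations
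$\prod_{i\in T}x_i=b$, where $|T|=3$ and $b=\pm1$. An instance of Max-3XOR is a vector
$\bw\in\{0,1\}^N$. Let $\bz(\bx)\in\{0,1\}^N$ indicate the equations satisfied by $\bx\in\{\pm1\}^n$.

\begin{corollary}\label{cor:xor}
Fix $\delta\in(0,1)$. Let $\cK_n\subseteq\reals^N$ contain every $\bz(\bx)$, and assume
\begin{align}
\sup_{\bz\in\cK_n}\<\bw,\bz\>\le(2-\delta)\max_{\bx}\<\bw,\bz(\bx)\>\qquad\mbox{for all }\bw\in\{0,1\}^N.
\end{align}
Then $\sdp(\cK_n)\ge\exp(c_\delta n^{1/6})$ for some $c_\delta>0$ and all large $n$.
\end{corollary}

The ratio $2$ is trivial, since a random assignment satisfies half of the equations. For this problem,
Corollary \ref{cor:xor} replaces the quasi-polynomial bound of \cite{LRS15} by the semidefinite analogue
of the bound of \cite{KMR17}.

\section{Main result}\label{sec:main}

\subsection{Notations and definitions}

The null model $(\Omega,\Q)$ is either $\reals^N$ with the standard Gaussian measure, or $\{0,1\}^N$
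with a product measure of full support. Let $(h_\alpha)$ be the usual orthonormal basis of Hermite or
Walsh polynomials, and $J_k$ the orthogonal projection onto the span of those of degree $|\alpha|=k$.
The noise operators are
\begin{align}
P_t=\sum_{k\ge0}e^{-kt}J_k\,,\qquad t\ge0\,.
\end{align}
They form a symmetric Markov semigroup. In the Gaussian case
$P_tf(\by)=\E f(e^{-t}\by+\sqrt{1-e^{-2t}}\,\bg)$ with $\bg\sim\Q$. In the product case $P_t$
resamples each coordinate with probability $1-e^{-t}$.

Operators act entrywise on vector- or matrix-valued functions, for which we set
$\|F\|_{L^p}=(\E_{\Q}\|F\|_F^p)^{1/p}$. The negative part of a symmetric matrix is denoted
by $\bM_-\succeq0$.

The planted model $\P$ is any probability measure on $\Omega$ with finite moments. Its
\emph{low-degree advantage} is
\begin{align}
\Adv_D(\P)=\sup\big\{\E_{\P}f:\ \deg f\le D,\ \E_{\Q}f^2\le1\big\}\,.
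\end{align}
If $\Q$ is Gaussian and $\P$ is the law of $\bu+\bg$, with $\bu$ independent of $\bg\sim\Q$,
then \cite{KWB22}
\begin{align}
\Adv_D(\P)^2=\sum_{k\le D}\frac1{k!}\,\E\<\bu,\bu'\>^k\,,\label{eq:ldlr}
\end{align}
where $\bu'$ is an independent copy of $\bu$. Every term of this sum is nonnegative.

\subsection{Statement of the result}

In the next three theorems, $C$ denotes a sufficiently large universal constant, and $L\ge1$ and
$\tau\in(0,1]$ are arbitrary.

\begin{theorem}\label{thm:main}
Let $D\ge CL^6\tau^{-5/2}$ and assume $\Adv_D(\P)\le e^L$. Let $\Psi:\Omega\to\reals^m$ be a polynomial
map of degree at most $D/2$, and let $\cC\subseteq\reals^m$ be convex. Assume that $m$,
$\|\Psi\|_{L^8}$ and $\sdp(\cC)$ are at most $e^L$. Then
\begin{align}
\Q(\Psi\in\cC)\ge1-e^{-CL}\qquad\Longrightarrow\qquad\E_{\P}\,\dist(P_\tau\Psi,\cC)\le e^{-L}\,.
\end{align}
\end{theorem}

In the Gaussian case with $\Psi(\by)=\by$ we have $P_\tau\Psi(\by)=e^{-\tau}\by$. Thus, if a small
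semidefinite program certifies a convex property of the noise, then the planted data, slightly shrunk,
have the same property up to a negligible error.

Theorem \ref{thm:main} follows from a statement about positivity.

\begin{theorem}\label{thm:pc}
Let $D\ge CL^6\tau^{-5/2}$. There is an operator $S=\sum_{k\le D/2}\varphi(k)J_k$, with real
coefficients and $\|S-P_\tau\|_{L^p\to L^p}\le e^{-10L}$ for $2\le p\le8$, such that the following hold
whenever $\Adv_D(\P)\le e^L$ and $r\le e^L$.
\begin{itemize}
\item[$(i)$] For every measurable $\bQ:\Omega\to\reals^{r\times r}$ with $0\preceq\bQ\preceq\bI$, we have
$\E_{\P}\Tr(S\bQ)_-\le e^{-L}$.
\item[$(ii)$] Let $\bM$ be a random $r\times r$ matrix with $0\preceq\bM\preceq\bI$, jointly distributed
with $\bY\sim\P$. Then
\begin{align}
\bLambda(\by)=\sum_{|\alpha|\le D/2}\varphi(|\alpha|)\,\E\{\bM h_\alpha(\bY)\}\,h_\alpha(\by)\label{eq:pc}
\end{align}
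satisfies $\E_{\Q}\Tr\,\bLambda_-\le e^{-L}$.
\end{itemize}
\end{theorem}

\begin{remark}
Let $\bM$ be the rescaled moment matrix of the hidden solution. With $e^{-\tau k}$ in place of
$\varphi(k)$, Eq.~\eqref{eq:pc} is the pseudo-calibrated moment matrix of \cite{BHK19} for the noisy
planted model.

In the setting of \eqref{eq:ldlr}, with $\bM$ independent of $\bg$ given $\bu$, this replacement is
harmless. It changes $\bLambda$ by at most $e^{-20L}\,r\sum_{k\le D/2}\E|\<\bu,\bu'\>|^k/k!$ in squared
$L^2$ norm. Each odd term is bounded by the sum of its two neighbors, so this is at most $3e^{-17L}$.
Hence $(ii)$ holds for the standard pseudo-calibration, with bound $2e^{-L}$.
\end{remark}

The technical core is an approximation theorem that does not mention the planted model.

\begin{theorem}\label{thm:sos}
Let $r\le e^L$ and let $d\ge CL^6\tau^{-5/2}$ be an integer. For every measurable
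$\bQ:\Omega\to\reals^{r\times r}$ with $0\preceq\bQ\preceq\bI$, there is a matrix polynomial $\bSigma$
of degree at most $2d$ such that
\begin{align}
\bSigma(\by)\succeq0\ \mbox{ for every }\by\in\Omega\,,\qquad\|P_\tau\bQ-\bSigma\|_{L^4}\le e^{-L}\,.
\end{align}
\end{theorem}

\begin{remark}
We do not expect the power $L^6$ to be optimal. Because of it, the theorems are useful when the
advantage is bounded up to degree at least a large power of $\log n$. This holds in the examples above.
It fails for planted clique, where the advantage diverges at degree of order $\log^2n$.
\end{remark}

\section{Proof outline}\label{sec:outline}

By duality, a semidefinite certificate for the input $\by$ is a matrix $\bQ(\by)\succeq0$ satisfying
some linear equations. Nothing is known about its dependence on $\by$. The equations survive smoothing
and truncation to low degree. If positivity also survives, we can evaluate the truncated certificate on
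planted data and obtain an approximate certificate there. Since errors are multiplied by the size $r$
of the matrix, we need accuracy $1/{\rm poly}(r)$ at degree ${\rm polylog}(r)$.

We obtain it in three steps.
\begin{enumerate}
\item The entropy $\E\Tr(\bQ\log\bQ)$ decreases under noise, and its range is logarithmic in $r$.
So, after a little noise, the square root $\bV=\bQ^{1/2}$ is stable under a much smaller noise $P_s$.
\item Jensen's inequality gives $(P_s\bV)^2\preceq P_s\bQ$. By stability, the left side carries two
thirds of the trace. The remainder is again positive semidefinite, so we can \emph{repeat the
construction on the remainder}. The error decays geometrically, while the total noise grows only
linearly.
\item Each factor $P_s\bV$ is exponentially close to a polynomial of low degree.
\end{enumerate}

The use of von Neumann entropy to approximate a positive matrix function by a low-degree square is due
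to \cite{LRS15}, where the degree grows polynomially with the inverse error. Step 2 is the new
ingredient, and makes this dependence polylogarithmic. Step 3 is a heat-smoothing estimate of the kind
proved in \cite{MN14,EI20}, whose method we follow. The passage from programs to matrix factorizations
is from \cite{GPT13,FMP15}, and the need to rescale them was addressed in \cite{BDP15}.

Theorem \ref{thm:amp} needs one more step, because above the spectral threshold $\bA$ is easy to tell
from noise. We reveal a Gaussian observation of $\bx_0$ with signal-to-noise ratio just above
$\gamma_*$, coupled to $\bW$ so that it essentially determines the action of $\bA$ on $O(\log n)$
directions. This uses Gaussian conditioning \cite{Bol14,BM11} and the comparison between matrix-vector
products and scalar channels of \cite{CMW20,MWu24}.

The part of the spike orthogonal to these directions is invisible to low-degree polynomials, even after
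it is slightly amplified. By Theorem \ref{thm:main}, amplifying it does not change the value of
\eqref{eq:program}. Hence the optimizer is uncorrelated with it.

\appendix

\section{Proof of Theorem \ref{thm:sos}}\label{app:sos}

\subsection{Entropy and square roots}

For $0\preceq\bQ\preceq\bI$, let $H(\bQ)=\E_{\Q}\Tr(\bQ\log\bQ)$ and $\mu(\bQ)=\E_{\Q}\Tr\,\bQ$. The
operators $P_t$ preserve $\mu$. Applying Jensen's inequality to a uniformly chosen eigenvalue gives
\begin{align}
-\mu(\bQ)\log\frac r{\mu(\bQ)}\le H(\bQ)\le0\,.\label{eq:range}
\end{align}

\begin{lemma}\label{lem:entropy}
Let $0\preceq\bQ\preceq\bI$, $\bV=\bQ^{1/2}$, $s>0$, and $\bQ'=P_s\bQ-(P_s\bV)^2$. Then
$0\preceq\bQ'\preceq\bI$ and
\begin{align}
\mu(\bQ')\le H(\bQ)-H(P_s\bQ)\,.
\end{align}
\end{lemma}
\begin{proof}
Let $(\bY,\bY')$ have both marginals $\Q$ and satisfy $\E\{f(\bY')|\bY\}=P_sf(\bY)$. Then
\[
\bQ'(\bY)=\E\big\{(\bV(\bY')-P_s\bV(\bY))^2\,\big|\,\bY\big\}\succeq0\,,
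\]
and $\bQ'\preceq P_s\bQ\preceq\bI$.

For $a,b\ge0$, the bound $\log x\ge1-1/x$ at $x=\sqrt{a/b}$ gives
$a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$. Let $\bM,\bM'\succeq0$ have eigenpairs $(a_i,\bu_i)$ and
$(b_j,\bv_j)$. Summing the scalar inequality with weights $\<\bu_i,\bv_j\>^2$ yields
\[
\Tr\big(\bM\log\bM-\bM\log\bM'-\bM+\bM'\big)\ge\|\bM^{1/2}-\bM'^{1/2}\|_F^2\,.
\]
Take $\bM=\bQ(\bY')$ and $\bM'=P_s\bQ(\bY)=\E\{\bM|\bY\}$. The range of $\bM$ lies in that of $\bM'$
almost surely, so the left side is finite. Its expectation is $H(\bQ)-H(P_s\bQ)$. Since $\bM'^{1/2}$ is a
function of $\bY$, the expectation of the right side is at least
$\E\|\bV(\bY')-P_s\bV(\bY)\|_F^2=\mu(\bQ')$.
\end{proof}

\begin{lemma}\label{lem:peel}
Let $\ell\ge\max(1,\log r)$ be an integer, $s=\tau/(12\ell^2)$, and $0\preceq\bQ\preceq\bI$. Then
\begin{align}
P_\tau\bQ=\sum_{j=0}^{J-1}P_{t_j}\big[(P_s\bV_j)^2\big]+\bR\,,\label{eq:peel}
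\end{align}
where $J\le2\ell$, $t_j\ge0$, $0\preceq\bV_j\preceq\bI$, $0\preceq\bR\preceq\bI$, and
$\mu(\bR)\le e^{-\ell}$.
\end{lemma}
\begin{proof}
Set $\bQ_0=\bQ$. Suppose $0\preceq\bQ_j\preceq\bI$ has been constructed, and stop if
$\mu_j=\mu(\bQ_j)\le e^{-\ell}$. Otherwise, by \eqref{eq:range}, all the numbers $H(P_{is}\bQ_j)$ lie in
$[-2\ell\mu_j,0]$. Hence there is an $i=i_j\in\{0,\dots,6\ell-1\}$ with
\[
H(P_{is}\bQ_j)-H(P_{(i+1)s}\bQ_j)\le\mu_j/3\,.
\]
Let $\bV_j=(P_{is}\bQ_j)^{1/2}$, and define $\bQ_{j+1}$ by
\begin{align}
P_{(i_j+1)s}\bQ_j=(P_s\bV_j)^2+\bQ_{j+1}\,.\label{eq:step}
\end{align}
By Lemma \ref{lem:entropy}, $0\preceq\bQ_{j+1}\preceq\bI$ and $\mu_{j+1}\le\mu_j/3$.

Since $\mu_0\le e^\ell$, the process stops after $J\le2\ell$ rounds. Each round uses time at most
$6\ell s$, so $t_j=\tau-\sum_{j'\le j}(i_{j'}+1)s$ is nonnegative. Apply $P_{t_j}$ to \eqref{eq:step}
and sum over $j$. The sum telescopes to \eqref{eq:peel}, with $\bR=P_{t_{J-1}}\bQ_J$ and $t_{-1}=\tau$.
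\end{proof}

\subsection{Polynomial approximation}

We use the following theorem of Liskevich and Perelmuter \cite{LP95}. For $1<p<\infty$, a symmetric
Markov semigroup extends analytically to contractions of complex $L^p$ in the sector
$|\arg t|<\arccos|1-2/p|$. For $2\le p\le8$ this angle exceeds $\pi/5$.

\begin{lemma}\label{lem:approx}
For $s\in(0,1]$ and an integer $d\ge1$, there is an operator $S_{s,d}=\sum_{k\le d}\varphi(k)J_k$ with
real coefficients such that
\begin{align}
\|P_s-S_{s,d}\|_{L^p\to L^p}\le\exp(-d\,s^{5/2}/200)\qquad\mbox{for }2\le p\le8\,.
\end{align}
\end{lemma}
\begin{proof}
Let $\Gamma=\{t\in{\mathbb C}:|\arg t|\le\pi/5\}\cup\{0\}$, and consider the compact set
$Z=\{e^{-t}:t\in\Gamma\}\cup\{0\}$. For $z\in Z$, the operator $T_z=\sum_kz^kJ_k$ is a contraction of
$L^p$. Since $5\tan(\pi/5)>\pi$, the set $Z$ contains the disc $|z|\le e^{-5}$.

Let $u$ be a complex polynomial divisible by $z^{d+1}$, with $|u|\le1$ on $Z$. By the Schwarz lemma,
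$|u(e^{-t})|\le e^{-d}$ when ${\rm Re}\,t=6$. Consider the function
\[
u(e^{-t})\exp(d\,t^{5/2}/200)
\]
on the triangle $\Gamma\cap\{{\rm Re}\,t\le6\}$. On the two slanted sides ${\rm Re}\,t^{5/2}=0$, and on
the vertical side $|t|^{5/2}<200$. So its modulus is at most $1$ on the boundary. The maximum principle
gives $|u(e^{-s})|\le\eta$, where $\eta=\exp(-ds^{5/2}/200)$.

By the Hahn--Banach and Riesz theorems, there is a complex measure $\omega$ on $Z$, of total variation at
most $\eta$, with $\int z^k\,\omega({\rm d}z)=e^{-sk}$ for all $k>d$. For real $f$ define
\[
S_{s,d}f=P_sf-{\rm Re}\int T_zf\;\omega({\rm d}z)\,.
\]
The coefficient of $J_k$ vanishes for $k>d$, and the last term has $L^p$ norm at most
$\eta\|f\|_{L^p}$.
\end{proof}

If $F$ has $m$ entries, each bounded by $b$, then Minkowski's inequality in $L^{p/2}$ gives
\begin{align}
\|(P_s-S_{s,d})F\|_{L^p}\le b\sqrt m\,\|P_s-S_{s,d}\|_{L^p\to L^p}\,.\label{eq:entrywise}
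\end{align}

\subsection{Conclusion of the proof}

Apply Lemma \ref{lem:peel} with $\ell=\lceil9L\rceil$. Since $\|\bR\|_F^2\le\Tr\,\bR\le r$, we have
$\|\bR\|_{L^4}^4\le re^{-\ell}\le e^{-8L}$. Define
\[
\bSigma=\sum_{j<J}P_{t_j}\big[(S_{s,d}\bV_j)^2\big]\,.
\]
This polynomial has degree at most $2d$. It is positive semidefinite at every point, because
$S_{s,d}\bV_j$ is symmetric and $P_t$ is an average.

We have $s\ge\tau/(1200L^2)$ and $d\ge CL^6\tau^{-5/2}$. For $C$ large, the bound in Lemma
\ref{lem:approx} is therefore at most $e^{-10L}$. By \eqref{eq:entrywise},
$\bG_j=(S_{s,d}-P_s)\bV_j$ satisfies $\|\bG_j\|_{L^8}\le e^{-9L}$. As $\|P_s\bV_j\|_{\op}\le1$,
\[
\big\|(S_{s,d}\bV_j)^2-(P_s\bV_j)^2\big\|_{L^4}\le2\|\bG_j\|_{L^4}+\|\bG_j\|_{L^8}^2\le3e^{-9L}\,.
\]
Each $P_{t_j}$ contracts $L^4$. Hence
$\|P_\tau\bQ-\bSigma\|_{L^4}\le6\ell e^{-9L}+e^{-2L}\le e^{-L}$. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:pc}}\label{app:main}

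Let $\bG$ be a vector or matrix polynomial of degree at most $D/2$. Then $\|\bG\|_F^2$ has degree at
most $D$, and therefore
\begin{align}
\E_{\P}\|\bG\|_F\le\big(\E_{\P}\|\bG\|_F^2\big)^{1/2}\le\Adv_D(\P)^{1/2}\,\|\bG\|_{L^4}\,.\label{eq:transfer}
\end{align}
This is the only way in which the planted model enters.

\subsection{Proof of Theorem \ref{thm:pc}}

Take $S=S_{\tau,\lfloor D/2\rfloor}$. It is within $e^{-10L}$ of $P_\tau$ by Lemma \ref{lem:approx}.

$(i)$ Theorem \ref{thm:sos}, with $5L$ in place of $L$, gives $\bSigma\succeq0$ of degree at most $D/2$
with $\|P_\tau\bQ-\bSigma\|_{L^4}\le e^{-5L}$. By \eqref{eq:entrywise}, $\bG=S\bQ-\bSigma$ satisfies
$\|\bG\|_{L^4}\le2e^{-5L}$. At every point of $\Omega$,
\[
\Tr(S\bQ)_-=\max_{0\preceq\bM\preceq\bI}\<-\bM,\bSigma+\bG\>\le\sqrt r\,\|\bG\|_F\,.
\]
Now \eqref{eq:transfer} gives $\E_{\P}\Tr(S\bQ)_-\le2e^{-4L}\le e^{-L}$.

$(ii)$ Let $\bQ(\by)$ be the projector onto the negative eigenspace of $\bLambda(\by)$. Expanding in the
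basis $(h_\alpha)$,
\[
\E_{\Q}\Tr\,\bLambda_-=-\E_{\Q}\<\bLambda,\bQ\>=-\E\<\bM,S\bQ(\bY)\>\le\E_{\P}\Tr(S\bQ)_-\,,
\]
and the claim follows from $(i)$. \qed

\subsection{Duality}

Semidefinite complexity is subadditive under intersections, and does not increase under affine
preimages. We also need the following standard fact \cite{GPT13,FMP15}.

\begin{lemma}\label{lem:dual}
Let $\cK$ be nonempty with $\sdp(\cK)=r$. There is a measurable map $\bz\mapsto\bQ(\bz)\succeq0$ from
$\cK$ to matrices of size at most $r+1$, such that every affine function that is nonnegative on $\cK$
equals $\<\bM,\bQ(\,\cdot\,)\>$ on $\cK$ for some $\bM\succeq0$. The cone of these functions has
semidefinite complexity at most $r+1$.
\end{lemma}
\begin{proof}
In \eqref{eq:lift}, restrict to the largest range of a feasible matrix. We may then assume that some
feasible matrix is positive definite. By strong duality, an affine function $f$ is nonnegative on $\cK$
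if and only if there are $\bM\succeq0$ and $b\ge0$ with $f(\bz)=\<\bM,\bQ\>+b$ for all
$(\bz,\bQ)\in\cA$. This condition is linear in $(f,\bM,b)$, which proves the second claim. For the
first, take the feasible $\bQ$ of least Frobenius norm above $\bz$, and append a diagonal entry $1$.
\end{proof}

In particular, let $h(\ba)=\sup_{\bz\in\cK}\<\ba,\bz\>$. Every sublevel set of $h$, and every affine
preimage of such a set, has complexity at most $\sdp(\cK)+1$.

\subsection{Proof of Theorem \ref{thm:main}}

Let $R=e^{10L}$ and $\cC'=\cC\cap[-R,R]^m$, so that $\sdp(\cC')\le3e^L$. Take $C\ge72$. By Markov's
inequality, $\Q(\Psi\notin\cC')\le2e^{-72L}$, and $\cC'$ contains a point $\bz_0$ of norm at most
$2e^L$. Let $F=\Psi$ where $\Psi\in\cC'$, and $F=\bz_0$ elsewhere. By H\"older's inequality,
$\|F-\Psi\|_{L^4}\le4e^{-8L}$.

Let $S$ be the operator of Theorem \ref{thm:pc}, with $20L$ in place of $L$. The polynomial
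\[
SF-P_\tau\Psi=(S-P_\tau)F+P_\tau(F-\Psi)
\]
has degree at most $D/2$. By \eqref{eq:entrywise} its $L^4$ norm is at most $5e^{-8L}$, so
\eqref{eq:transfer} gives
\begin{align}
\E_{\P}\|SF-P_\tau\Psi\|_2\le5e^{-7L}\,.\label{eq:close}
\end{align}

For $\|\ba\|_2\le1$, let $\sigma(\ba)=\sup_{\bz\in\cC'}\<\ba,\bz\>$. Fix a finite set $A$ of such
vectors, containing $0$. By Lemma \ref{lem:dual},
\begin{align}
\sigma(\ba)-\<\ba,F(\by)\>=\<\bM_{\ba},\bQ(\by)\>\qquad(\ba\in A,\ \by\in\Omega)\,,\label{eq:slack}
\end{align}
with positive semidefinite matrices of size $r\le e^{3L}$. The left side lies in $[0,e^{12L}]$.

We now rescale this factorization. Compress all matrices to the range of $\sum_{\ba}\bM_{\ba}$. Let
$\overline\bM$ maximize the determinant over the convex hull of the $\bM_{\ba}$. The first-order condition
is $\Tr(\overline\bM^{-1}\bM_{\ba})\le r$. Replace $\bM_{\ba}$ by
$\overline\bM^{-1/2}\bM_{\ba}\overline\bM^{-1/2}$, and $\bQ$ by
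$\overline\bM^{1/2}\bQ\overline\bM^{1/2}$. Then \eqref{eq:slack} still holds and
$\bM_{\ba}\preceq r\bI$. Moreover $\Tr\,\bQ(\by)\le e^{12L}$, being a convex combination of the left
sides of \eqref{eq:slack}.

Applying $S$ to \eqref{eq:slack} gives an identity between polynomials. Hence, everywhere on $\Omega$,
\[
\<\ba,SF\>-\varphi(0)\sigma(\ba)=-\<\bM_{\ba},S\bQ\>\le r\,\Tr(S\bQ)_-\,.
\]
We use Theorem \ref{thm:pc}$(i)$ for $e^{-12L}\bQ$, together with $|\varphi(0)-1|\le e^{-200L}$ and
$|\sigma(\ba)|\le e^{11L}$, to get
\[
\E_{\P}\max_{\ba\in A}\big\{\<\ba,SF\>-\sigma(\ba)\big\}\le2e^{-5L}\,.
\]
Let $A$ increase to a dense subset of the unit ball. The maximum increases to $\dist(SF,\cC')$.
Monotone convergence and \eqref{eq:close} complete the proof. \qed

\section{Proof of Theorem \ref{thm:amp} and Proposition \ref{prop:rank}}\label{app:amp}

In this appendix $c,C>0$ denote constants independent of $n$. For a projector $\bPi$ we write
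$\bPi^\perp=\bI-\bPi$. We recall that $q$ is smooth, with
$q'(\gamma)=\E\{\Var(X_0|\sqrt\gamma X_0+G)^2\}>0$ \cite{GWSV11}.

\subsection{Conditioning lemma}

\begin{lemma}\label{lem:cond}
For every $\eps>0$ there are $\kappa>1$ and $v<1/(\kappa\lambda^2)$ with the following property.
The pair $(\bx_0,\bA)$ can be constructed together with:
\begin{itemize}
\item a $\sigma$-algebra $\cG$, given which the entries of $\bx_0$ are independent;
\item a $\cG$-measurable projector $\bPi$ of rank $O(\log n)$;
\item a $\cG$-measurable list $\cB$ of $\exp(O(\log^2n))$ symmetric matrices;
\item a matrix $\tbW\sim\GOE(n)$ independent of $(\bx_0,\cG)$.
\end{itemize}
Set $\bU=(\lambda/n)\bPi^\perp\bx_0\bx_0^{\sT}\bPi^\perp$ and $\bW^\perp=\bPi^\perp\tbW\bPi^\perp$. With
probability tending to one,
\begin{align}
&\|\bPi\bx_0\|_2^2\le n(\gamma_*+\eps)/\lambda^2\,,\label{eq:c1}\\
&\|\bPi^\perp\E(\bx_0|\cG)\|_2^2\le\log^3n\,,\qquad\sum_{i=1}^n\Var(x_{0,i}|\cG)^2\le vn\,,\label{eq:c2}\\
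&\min_{\bB\in\cB}\|\bA-\bB-\bU-\bW^\perp\|_{\op}\le n^{-1/3}\,.\label{eq:c3}
\end{align}
\end{lemma}
\begin{proof}
\emph{A perturbed state evolution.} There is $\gamma'\in(0,\gamma_*+\eps)$ with
$\lambda^2q(\gamma')<\gamma'$. Choose $\kappa>1$ and $\gamma_0>0$ such that
$\gamma_0+\kappa\lambda^2q(\gamma')<\gamma'$. By Sard's theorem, we may take $\gamma_0$ to be a regular
value of $\gamma\mapsto\gamma-\kappa\lambda^2q(\gamma)$. The sequence
\[
\gamma_{t+1}=\gamma_0+\kappa\lambda^2q(\gamma_t)
\]
increases strictly to the smallest fixed point $\bar\gamma<\gamma'$. At this first crossing
$\kappa\lambda^2q'(\bar\gamma)\le1$, and regularity excludes equality. Fix $v$ with
$q'(\bar\gamma)<v<1/(\kappa\lambda^2)$.

Let $\Delta_0=\gamma_0$ and $\Delta_t=\gamma_t-\gamma_{t-1}$ for $t\ge1$. These increments decay
geometrically. Let $T$ be the first $t$ with $n\Delta_{t+1}<\log^2n$. Then $T\to\infty$ and
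$T=O(\log n)$.

\emph{The revealed directions.} Let $\bg_t,\bg'_t\sim\normal(0,\bI_n)$, $\zeta_t\sim\normal(0,1)$ and
$\tbW$ be independent of each other and of $\bx_0$. For $0\le t\le T$ put
\[
\by_t=\sqrt{\Delta_t}\,\bx_0+\bg_t\,,\qquad\bm_t=\E(\bx_0|\by_0,\dots,\by_t)\,,\qquad\bm_{-1}=0\,.
\]
Let $\cG$ be generated by $(\by_t,\bg_t',\zeta_t)_{t\le T}$. The observations up to time $t$ are equivalent
to one observation at signal-to-noise ratio $\gamma_t$. So $\|\bm_t-\bm_{t-1}\|_2^2$ is a sum of $n$
bounded i.i.d.\ terms, and by the martingale property
\begin{align}
\E\|\bm_t-\bm_{t-1}\|_2^2=\frac{n\Delta_{t+1}}{\kappa\lambda^2}\,.\label{eq:incr}
\end{align}

Choose orthonormal vectors $\bff_1,\dots,\bff_T$ such that $\bff_t$ is a function of
$\by_0,\dots,\by_{t-1}$ and $\bm_{t-1}$ lies in the span of $\bff_1,\dots,\bff_t$. Let $\bPi_t$ be the
projector onto this span, and $\bPi=\bPi_T$. Since $\bff_t\perp\bm_{t-2}$, the coefficient
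$a_t=\<\bx_0,\bff_t\>$ satisfies
\[
|a_t|\le\|\bm_{t-1}-\bm_{t-2}\|_2+|\<\bx_0-\bm_{t-1},\bff_t\>|\,.
\]
Recall that $n\Delta_t\ge\log^2n$ for $1\le t\le T$. By \eqref{eq:incr} and Bernstein's inequality, the
square of the first term is at most $n\Delta_t/(\sqrt\kappa\lambda^2)$, except with probability
$e^{-c\log^2n}$. By Hoeffding's inequality, conditionally on $\by_0,\dots,\by_{t-1}$, the second term is at
most $(\log n)^{3/4}$, except with probability $2e^{-c(\log n)^{3/2}}$. Hence, with high probability,
\begin{align}
\lambda^2a_t^2\le n\Delta_t\qquad\mbox{for all }1\le t\le T\,.\label{eq:at}
\end{align}
Summing over $t$ gives \eqref{eq:c1}.

Next, $\E(\bx_0|\cG)=\bm_T$ and $\|\bPi^\perp\bm_T\|_2\le\|\bm_T-\bm_{T-1}\|_2$. So the first bound in
\eqref{eq:c2} follows from \eqref{eq:incr} and Markov's inequality. The second concerns a sum of bounded
i.i.d.\ terms of mean $q'(\gamma_T)\to q'(\bar\gamma)<v$, and follows from Chebyshev's inequality.

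\emph{The coupling.} Let $\theta_t$ be $\lambda a_t/\sqrt{n\Delta_t}$ clipped to $[-1,1]$. Define
\begin{align*}
\bw_t&=\bPi_t^\perp\Big(\theta_t\bg_t+\sqrt{1-\theta_t^2}\,\bg_t'\Big)\,,\\
\bW&=\frac1{\sqrt n}\sum_{t=1}^T\Big(\sqrt2\,\zeta_t\bff_t\bff_t^{\sT}+\bff_t\bw_t^{\sT}+\bw_t\bff_t^{\sT}\Big)+\bW^\perp.
\end{align*}
Let $\cF_t$ be generated by $\bx_0$ and $(\bg_j,\bg'_j,\zeta_j)_{j\le t}$. We claim that, given $\cF_t$, the
matrix $\bPi_t^\perp\bW\bPi_t^\perp$ has the law of a $\GOE(n)$ matrix compressed by $\bPi_t^\perp$.

This holds for $t=T$. Suppose it holds for $t\ge1$. The quantities $\bff_t$, $\bPi_t$ and $\theta_t$ are
$\cF_{t-1}$-measurable. So, given $\cF_{t-1}$, the vector $\bw_t$ is standard Gaussian on the range of
$\bPi_t^\perp$, and $\zeta_t$, $\bw_t$ and $\bPi_t^\perp\bW\bPi_t^\perp$ are independent. These are the
three blocks of $\bPi_{t-1}^\perp\bW\bPi_{t-1}^\perp$, so the claim holds for $t-1$. At $t=0$, where
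$\bPi_0=0$, it says that $\bW\sim\GOE(n)$ is independent of $\bx_0$. We define $\bA$ by \eqref{eq:model}.

On the event \eqref{eq:at} we have $\lambda a_t/\sqrt n=\theta_t\sqrt{\Delta_t}$. Decomposing the spike into
the same blocks gives $\bA=\bB(\theta)+\bU+\bW^\perp$, where
\begin{align*}
\bB(\theta)&=\sum_{t=1}^T\Big\{\Big(\frac{\theta_t^2\Delta_t}\lambda+\sqrt{\frac2n}\,\zeta_t\Big)\bff_t\bff_t^{\sT}
+\bff_t\bb_t^{\sT}+\bb_t\bff_t^{\sT}\Big\}\,,\\
\bb_t&=\frac1{\sqrt n}\bPi_t^\perp\Big(\theta_t\by_t+\sqrt{1-\theta_t^2}\,\bg_t'\Big)\,.
\end{align*}
The map $\theta\mapsto\bB(\theta)$ on $[-1,1]^T$ is $\cG$-measurable. With high probability it satisfies
$\|\bB(\theta)-\bB(\theta')\|_{\op}\le CT\|\theta-\theta'\|_\infty^{1/2}$. Let $\cB$ be the list of its
values on a grid of spacing $1/n$. This gives \eqref{eq:c3}.
\end{proof}

\subsection{The remaining spike is invisible at low degree}

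Given $\cG$, identify the symmetric matrices on the range of $\bPi^\perp$ with $\reals^N$ through the
Frobenius inner product. Then $\sqrt{n/2}\,\bW^\perp$ has the standard Gaussian law $\Q$. Let $\P$ be the
conditional law of
\begin{align}
\bY=\sqrt{n/2}\,\big(\sqrt\kappa\,\bU+\bW^\perp\big)\,.
\end{align}

\begin{lemma}\label{lem:adv}
On the event \eqref{eq:c2}, we have $\Adv_{cn}(\P)\le n^C$ for all large $n$.
\end{lemma}
\begin{proof}
Let $\bx,\bx'$ be independent samples from the conditional law of $\bx_0$, and
$\xi=\<\bx,\bPi^\perp\bx'\>$. By \eqref{eq:ldlr},
\begin{align}
\Adv_D(\P)^2=\E\sum_{k\le D}\frac1{k!}\Big(\frac{\kappa\lambda^2\xi^2}{2n}\Big)^k\,.\label{eq:advxi}
\end{align}
Fix $v'$ with $v<v'<1/(\kappa\lambda^2)$. We claim that, for a small constant $a>0$,
\begin{align}
\Pr(|\xi|\ge t)\le n^C\exp\Big(-\frac{t^2}{2v'n}\Big)\qquad\mbox{for }0\le t\le an\,.\label{eq:tail}
\end{align}
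We may assume $t\ge\sqrt n$. Write $\bm=\E(\bx_0|\cG)$, $\be=\bPi^\perp\bm$, $\bz=\bx-\bm$ and
$\bz'=\bx'-\bm$. Then
\[
\xi=\<\bz,\bz'\>-\<\bPi\bz,\bPi\bz'\>+\<\be,\bz+\bz'\>+\|\be\|_2^2\,.
\]
For a small constant $\eta>0$, we bound the four terms as follows.
\begin{itemize}
\item By Bernstein's inequality and \eqref{eq:c2}, the first exceeds $(1-3\eta)t$ in absolute value with
probability at most $2\exp\{-(1-3\eta)^2t^2/(2vn+Ct)\}$.
\item By Hoeffding's inequality and a $1/2$-net, $\Pr(\|\bPi\bz\|_2^2\ge\eta t)\le5^{{\rm rank}(\bPi)}e^{-c\eta t}$.
This controls the second.
\item The third exceeds $\eta t$ in absolute value with probability at most $2\exp(-c\eta^2t^2/\log^3n)$.
\item The fourth is less than $\eta t$.
\end{itemize}
Choosing first $\eta$ and then $a$ small enough gives \eqref{eq:tail}.

On $\{|\xi|\le an\}$, bound the sum in \eqref{eq:advxi} by the exponential. Since $\kappa\lambda^2<1/v'$,
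this event contributes at most $n^{C'}$. On the complement use $|\xi|\le Cn$, so that the sum is at most
$(C'n/D)^D$ for $D\le n$. This event has probability at most $n^Ce^{-a^2n/(2v')}$. Its contribution
vanishes when $D=\lfloor cn\rfloor$ with $c$ small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:amp}}

Fix $\eps>0$ and use the construction of Lemma \ref{lem:cond}. Define
\[
h(\bZ)=\sup_{(\bX,u)\in\cK_n}\big\{\<\bZ,\bX\>-u\big\}\,.
\]
Because $\bX\succeq0$ and $\Tr\,\bX\le1$, the function $h$ is increasing in the semidefinite order and
$1$-Lipschitz in operator norm.

Fix $\tau\in(0,1)$. Condition on $\cG$ and assume \eqref{eq:c2}. For $\bB\in\cB$, let
$H_{\bB}=\E\{h(\bB+\bW^\perp)|\cG\}$. By Gaussian concentration,
\begin{align}
|h(\bB+\bW^\perp)-H_{\bB}|\le\tau\label{eq:null}
\end{align}
except with probability $2e^{-n\tau^2/4}$. Therefore the convex set
\[
\cC_{\bB}=\big\{\bZ\in\reals^N:\ h(\bB+\sqrt{2/n}\,\bZ)\le H_{\bB}+\tau\big\}
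\]
has $\Q$-measure at least $1-2e^{-n\tau^2/4}$. By Lemma \ref{lem:dual},
$\sdp(\cC_{\bB})\le\sdp(\cK_n)+1$.

In view of Lemma \ref{lem:adv}, Theorem \ref{thm:main} applies with $\Psi$ the identity and
$L=c_\tau n^{1/6}$. By Markov's inequality, $\dist(e^{-\tau}\bY,\cC_{\bB})\le1$ except with probability
$e^{-L}$. In that case, for large $n$,
\begin{align}
h\big(\bB+e^{-\tau}(\sqrt\kappa\,\bU+\bW^\perp)\big)\le H_{\bB}+2\tau\,.\label{eq:planted}
\end{align}

Since $|\cB|=\exp(O(\log^2n))$, with high probability \eqref{eq:null} and \eqref{eq:planted} hold for all
$\bB\in\cB$. Also $\|\sqrt\kappa\,\bU+\bW^\perp\|_{\op}\le C$ with high probability. Take the matrix $\bB$
that achieves \eqref{eq:c3}. Using $\bU\succeq0$ for the second inequality, we obtain
\[
h\big(\bA+(\sqrt\kappa-1)\bU\big)\le H_{\bB}+C\tau\,,\qquad h(\bA)\ge H_{\bB}-2\tau\,,
\]
with $C$ independent of $\tau$. The point $(\hbX,\hat u)$ is feasible and nearly optimal for $\bA$, so
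\[
(\sqrt\kappa-1)\<\bU,\hbX\>\le h\big(\bA+(\sqrt\kappa-1)\bU\big)-h(\bA)+o(1)\le(C+2)\tau+o(1)\,.
\]
As $\tau$ is arbitrary,
\begin{align}
\frac1n\big\|\hbX^{1/2}\bPi^\perp\bx_0\big\|_2^2=o_P(1)\,.\label{eq:perp}
\end{align}

Write $\bx_0=\bPi\bx_0+\bPi^\perp\bx_0$. By \eqref{eq:c1} and \eqref{eq:perp},
\[
\frac1n\<\bx_0,\hbX\bx_0\>\le\frac{\gamma_*+\eps}{\lambda^2}\|\hbX\|_{\op}+o_P(1)\,.
\]
This proves \eqref{eq:overlap}, because $\eps$ is arbitrary. Equation \eqref{eq:mse} follows by expanding
the square and using $\|\hbX\|_{\op}\le\|\hbX\|_F$ and $\|\bx_0\|_2^2/n\to1$. Finally, an eigenvector as in
the statement satisfies $\delta\<\bv,\bPi^\perp\bx_0\>^2\le\|\hbX^{1/2}\bPi^\perp\bx_0\|_2^2$. Together with
\eqref{eq:c1} and \eqref{eq:perp}, this gives \eqref{eq:evec}. \qed

\subsection{Proof of Proposition \ref{prop:rank}}

No conditioning is needed. Take $\bPi=0$, $\cB=\{0\}$, $\bU=(\lambda/n)\bV\bV^{\sT}$, and $\kappa>1$ with
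$\kappa\lambda^2<1$. Equation \eqref{eq:advxi} holds with $\xi=\|\bV^{\sT}\bV'\|_F$, for an independent copy
$\bV'$. The matrix $\bV^{\sT}\bV'$ is a sum of $n$ i.i.d.\ bounded centered vectors in $\reals^{k^2}$, with
identity covariance. Bernstein's inequality on a fine net of the unit sphere gives \eqref{eq:tail} for any
$v'>1$. The rest of the argument, up to $\<\bU,\hbX\>=o_P(1)$, is unchanged. \qed

\section{Proofs for Section \ref{sec:cert}}\label{app:cert}

\subsection{Proof of Corollary \ref{cor:sk}}

We use the planted model of Bandeira, Kunisky and Wein \cite{BKW20}. Fix $\eps,\tau\in(0,1)$ and
$m=\lfloor(1-\eps)n\rfloor$. Under $\Q$, the matrix $\bY\in\reals^{n\times m}$ is standard Gaussian. Under
$\P$, a vector $\bx\in\{\pm1\}^n$ is drawn uniformly, and the columns of $\bY$ are i.i.d.\
$\normal(0,\bI-(1-\tau)\bx\bx^{\sT}/n)$. They prove that $\Adv_D(\P)=O(1)$ for $D=o(n/\log n)$ whenever
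$(1-\tau)^2<\lim n/m$, as is the case here.

Intersect $\cK_n$ with $\{\bX\succeq0,\ \Tr\,\bX=1\}$, which adds at most $n$ to its complexity. Then
$h(\bZ)=\sup_{\bX\in\cK_n}\<\bZ,\bX\>$ is increasing and $1$-Lipschitz. By Gaussian concentration, it
suffices to rule out that $\E h(\bW)\le2-\delta$ along a subsequence, for fixed $\delta\in(0,1)$. Suppose
that this happens.

Let $\Psi=\bY\bY^{\sT}/n$ with $\bY\sim\Q$. By rotational invariance, we can couple $\bW$ so that it has the
same eigenvectors as $\Psi$, with its $n-m$ largest eigenvalues on the kernel of $\Psi$. For $\eps$ small,
the following hold with probability $1-e^{-cn}$:
\begin{itemize}
\item these $n-m$ eigenvalues exceed $2-\delta/2$, and $\bW\succeq-3\bI$;
\item the nonzero eigenvalues of $\Psi$ exceed $\eps^2/8$;
\item $h(\bW)\le2-5\delta/6$.
\end{itemize}
With $K=40/\eps^2$ we then have $\bW\succeq(2-\delta/2)\bI-K\Psi$. Hence $\Psi$ belongs to
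$\cC=\{\bZ:h(-K\bZ)\le-\delta/3\}$.

Apply Theorem \ref{thm:main} with $\tau=\delta/(18K)$ and $L=2n^{1/6}/\log n$. It shows that
$\dist(P_\tau\Psi,\cC)\to0$ in probability under $\P$. On the other hand,
\[
P_\tau\Psi=e^{-2\tau}\Psi+(1-e^{-2\tau})\frac mn\bI\,,
\]
so $\<\bx,P_\tau\Psi\,\bx\>/n\le3\tau$ with high probability under $\P$. This gives
$h(-KP_\tau\Psi)\ge-\delta/6$, and thus $\dist(P_\tau\Psi,\cC)\ge\delta/(6K)$, a contradiction. \qed

\subsection{Proof of Corollary \ref{cor:xor}}

Intersect $\cK_n$ with $[0,1]^N$, so that $h(\bw)=\sup_{\bz\in\cK_n}\<\bw,\bz\>$ is $\sqrt N$-Lipschitz.
Under $\Q$, let the $w_e$ be i.i.d.\ Bernoulli with mean $p=Kn/N$. If $K=K(\delta)$ is large, a Chernoff
bound and a union bound over $\bx$ give $\max_{\bx}\<\bw,\bz(\bx)\>\le(1/2+\delta/8)Kn$ with probability
$1-e^{-n}$. Therefore
\[
\cC=\{\bw\in\reals^N:\ h(\bw)\le(1-\delta/4)Kn\}
\]
satisfies $\Q(\cC)\ge1-e^{-n}$.

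Under $\P$, draw $\bx$ uniformly, and let the $w_e$ be independent Bernoulli with means $2p\,z_e(\bx)$.
Given $\bx$, the standardized coordinate $e=(T,b)$ has mean $\sqrt{p/(1-p)}\;b\prod_{i\in T}x_i$. Hence, for
independent uniform signs $s_i$,
\begin{align*}
\Adv_D(\P)^2&=\sum_{|E|\le D}\Big(\frac p{1-p}\Big)^{|E|}\,\E\prod_{(T,b)\in E}\prod_{i\in T}s_i\\
&\le\sum_{k\le D}\frac{(2p)^k}{k!}\,\E\Big(\sum_{i=1}^ns_i\Big)^{3k}
\le\sum_{k\le D}\big(CK\sqrt{k/n}\big)^k\,.
\end{align*}
The first inequality holds because every monomial in the $s_i$ has nonnegative expectation. The second uses
$\E|\sum_is_i|^{3k}\le(3kn)^{3k/2}$. Thus $\Adv_{cn}(\P)\le2$ for a small $c=c(\delta)>0$.

Suppose $\sdp(\cK_n)<\exp(c_\delta n^{1/6})$ for infinitely many $n$, with $c_\delta$ small. Along this
subsequence, Theorem \ref{thm:main} applies with $\Psi(\bw)=\bw$, $\tau=\delta/8$ and $L=2c_\delta n^{1/6}$.
It gives $\E_{\P}h(P_\tau\Psi)\le(1-\delta/4)Kn+o(1)$. But $P_\tau\Psi\ge e^{-\tau}\bw$ entrywise, so
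\[
\E_{\P}h(P_\tau\Psi)\ge e^{-\tau}\,\E\<\bw,\bz(\bx)\>=e^{-\tau}Kn\ge(1-\delta/8)Kn\,,
\]
a contradiction. \qed

\end{document}
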